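\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\title{The number of Hamilton cycles in cores of random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\bin}{Bin}
\DeclareMathOperator{\Po}{Po}
\DeclareMathOperator{\ham}{ham}
\DeclareMathOperator{\df}{def}

\begin{document}
\maketitle

\begin{abstract}
Let $\tau_k$ be the first time at which the random graph process $\{G_t\}$ on $n$ vertices has a nonempty $k$-core. Krivelevich, Lubetzky and Sudakov proved that for fixed $k\ge15$ the core is, with high probability, Hamiltonian at all times $t\ge\tau_k$, and Anastos extended this to $k\ge4$. We determine the exponential order of the number of its Hamilton cycles. For every fixed $k\ge3$, with high probability and simultaneously for all $t\ge\tau_k$, this number is $e^{(h+o(1))N}$, where $N$ is the order of the core and $h>0$ is the function of $k$ and $t/n$ predicted by the cavity method. In particular, the edge that creates the $k$-core gives it exponentially many Hamilton cycles.
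\end{abstract}

\section{Introduction}

In the random graph process $\{G_t\}_{t\ge0}$, the edges of the complete graph on $n$ vertices are inserted one by one in a uniformly random order. Bollob\'as~\cite{Bol} and Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} proved that with high probability (w.h.p.) it becomes Hamiltonian at the step where its minimum degree reaches 2. Glebov and Krivelevich~\cite{GK} showed that at this step it already has $((1+o(1))\log n/e)^n$ Hamilton cycles.

This takes about $\frac12n\log n$ steps, but large subgraphs without vertices of low degree appear much earlier. The \emph{$k$-core} $G^{(k)}$ of a graph $G$ is its largest subgraph of minimum degree at least $k$. Fix $k\ge3$, let $N_t$ be the order of $G_t^{(k)}$, and let $\tau_k=\min\{t:N_t>0\}$. Pittel, Spencer and Wormald~\cite{PSW} proved that w.h.p.\ $\tau_k=(c_k/2+o(1))n$, where $c_k=\min_{\lambda>0}\lambda/\P(\Po(\lambda)\ge k-1)$. From then on the core is governed by the largest root $\lambda_t$ of
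\begin{equation}\label{eq-lambda}
\lambda=\max\{2t/n,\,c_k\}\;\P(\Po(\lambda)\ge k-1)\,.
\end{equation}
It has $(\P(\Po(\lambda_t)\ge k)+o(1))n$ vertices, already at $t=\tau_k$.

Bollob\'as, Cooper, Fenner and Frieze~\cite{BCFF} showed that the $k$-core is Hamiltonian when $t/n$ is a large enough constant, of order $k^3$. Krivelevich, Lubetzky and Sudakov~\cite{KLS} proved that for $k\ge15$ it is w.h.p.\ Hamiltonian for all $t\ge\tau_k$. Montgomery~\cite{Mon} obtained a resilient version for large $k$, and Anastos~\cite{Ana} lowered the bound to $k\ge4$. For $k=3$, Anastos and Frieze~\cite{AF} treated random graphs of minimum degree 3 with at least $2.67$ edges per vertex; the newborn 3-core has about $1.8$.

These results do not determine how many Hamilton cycles there are. For random regular graphs the answer is known from the second moment method~\cite{RW,Jan95}. Marinari and Semerjian~\cite{MS} argued that this method fails once the degrees fluctuate, and used the nonrigorous cavity method to predict the growth rate of the number of long cycles.

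\medskip\noindent\textbf{Main results.} We prove this prediction for the Hamilton cycles of the core, for every $k\ge3$ and at every time. Given $\lambda>0$, let $D$ and $\hat D$ be $\Po(\lambda)$ variables conditioned to be at least $k$ and at least $k-1$, respectively. Write $e_1(y)=\sum_iy_i$ and $e_2(y)=\sum_{i<j}y_iy_j$, and consider the equation
\begin{equation}\label{eq-rde}
Y\overset{d}{=}\frac{e_1(Y_1,\ldots,Y_{\hat D})}{e_2(Y_1,\ldots,Y_{\hat D})}\,,
\end{equation}
where the $Y_i$ are copies of $Y$, independent of each other and of $D,\hat D$. We will show that it has exactly one solution on $(0,\infty)$. With this solution, set
\begin{equation}\label{eq-h}
h_k(\lambda)=\E\log e_2(Y_1,\ldots,Y_D)-\tfrac12\,\E D\cdot\E\log(1+Y_1Y_2)\,.
\end{equation}
Let $\ham(G)$ denote the number of Hamilton cycles of $G$.

\begin{maintheorem}\label{thm-1}
Fix $k\ge3$. The function $h_k$ is continuous and strictly positive, and $h_k(\lambda)=\log\lambda-1+o(1)$ as $\lambda\to\infty$. W.h.p.\ the random graph process satisfies
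\[ \ham\big(G_t^{(k)}\big)=\exp\big((h_k(\lambda_t)+o(1))N_t\big)\qquad\mbox{for all }\ \tau_k\le t\le\tbinom n2\,,\]
where the $o(1)$-term is uniform in $t$.
\end{maintheorem}

For comparison, putting $D=k$ and $\hat D=k-1$ in these formulas gives $Y^2=2/(k-2)$ and $e^{h}=(k-1)(1-2/k)^{(k-2)/2}$, the known growth rate for random $k$-regular graphs.

A \emph{2-matching} in a graph on $N$ vertices is an edge set $M$ of maximum degree at most 2, and its \emph{deficiency} is $\df M=2N-2|M|$. We count the 2-matchings of small deficiency starting from a theorem of Salez~\cite{Sal}, and this gives the upper bound. For the lower bound we follow the general plan of~\cite{GK} and show that most of them are close to Hamilton cycles. This is done by our second result, which holds for all graphs that are sparse in the following sense. A graph on $N$ vertices is \emph{$C$-sparse} if
\begin{itemize}\setlength{\itemsep}{0pt}
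\item[(S1)] every set of $1\le s\le N/C$ vertices spans at most $s+Cs/\log(N/s)$ edges;
\item[(S2)] for every $s$ there are at most $NC^s$ connected sets of $s$ vertices;
\item[(S3)] the squares of the degrees sum to at most $CN$.
\end{itemize}
A vertex set $Z$ is \emph{$\zeta$-thin} if $|Z|\le\zeta N$ and $|Z\cap S|\le\zeta(|S|+\log N)$ for every connected set $S$.

\begin{maintheorem}\label{thm-2}
Fix $C\ge3$ and $\delta>0$. For every sufficiently small $\alpha>0$ there is $\zeta>0$ such that the following holds for large $N$. Let $\Gamma$ be a graph of minimum degree at least $3$ on a set $V$ of $N$ vertices, let $M\subset\Gamma$ be a 2-matching with $\df M\le\alpha N$, let $Z\subset V$, and let $R\sim\cG(V\setminus Z,\delta/N)$. With probability at least $1-N^{-5}$, if $\Gamma\cup R$ is $C$-sparse and $Z$ is $\zeta$-thin in it, then $\Gamma\cup R$ has a Hamilton cycle $H$ with $|H\triangle M|\le\sqrt\alpha\,N$.
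\end{maintheorem}

The difficulty at minimum degree 3 is that small sets do not expand enough to guarantee that P\'osa's rotations~\cite{Posa} produce many endpoints (see~\cite{FP}). We use only the fact that there is always one rotation that does not undo the previous one. A long sequence of these meets several sprinkled edges, and the sprinkled edges supply the branching. The resulting search must also absorb the cycles of a 2-factor, each of length $\Omega(\log N)$. Waiting for random edges to hit them could take $\sum_jN/(j\log N)\asymp N$ steps, which is more than the $\delta N$ edges allow. By rotating from the cycles as well, we enlarge the target by an arbitrarily large constant factor.

To find sprinkled edges inside the core we adapt the idea of~\cite{KLS} of conditioning on its vertex set. In our version, random edges are deleted subject to the minimum degree staying at least $k$. The deleted edges then contain an independent binomial random graph on the \emph{whole} core.

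\medskip\noindent\textbf{Organization and notation.} Section~\ref{sec-count} derives Theorem~\ref{thm-1} from Theorem~\ref{thm-2} and three lemmas. The lemmas are proved in \S\ref{sec-cores} and Theorem~\ref{thm-2} in \S\ref{sec-ham}. Some questions are collected in \S\ref{sec-open}.

We write $\cG(V,p)$ for the binomial random graph on $V$, and $e(A,B)$ for the number of ordered adjacent pairs in $A\times B$. A vertex is \emph{unsaturated} if its degree in $M$ is less than 2. \emph{Alternating} walks begin with an edge outside $M$, and an \emph{augmenting} path is an alternating path of odd length between unsaturated vertices. Sparsity and thinness pass to spanning subgraphs, and also, with adjusted constants, to subgraphs on a constant fraction of the vertices. By (S3), the degrees in a set $X$ sum to at most $\sqrt{CN|X|}$, so neighborhoods of bounded radius of small sets are small.

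\section{Counting Hamilton cycles throughout the process}\label{sec-count}

We treat bounded and large average degrees separately. Throughout, $k\ge3$ is fixed.

\begin{theorem}\label{thm-small}
Fix $c,\epsilon>0$. W.h.p., $\big|N_t^{-1}\log\ham(G_t^{(k)})-h_k(\lambda_t)\big|\le\epsilon$ for all $\tau_k\le t\le cn$.
\end{theorem}

\begin{theorem}\label{thm-large}
For every $\epsilon>0$ there is $c$ such that, with probability at least $1-\epsilon-o(1)$, we have $\big|N_t^{-1}\log\ham(G_t^{(k)})-\log(2t/n)+1\big|\le\epsilon$ for all $t\ge cn$.
\end{theorem}

The proofs rest on the following lemmas.

\begin{lemma}\label{lem-h}
For every $\lambda>0$, equation~\eqref{eq-rde} has a unique solution on $(0,\infty)$, and $\E|\log Y|<\infty$. The function $h_k$ is continuous and strictly positive.
\end{lemma}

\begin{lemma}\label{lem-sparse}
Given $c\ge1$ and $\epsilon>0$ there is $C$, and given also $\zeta>0$ there is $\beta>0$, with the following property. Suppose that an event $\cE$, a random graph $G$ on $[n]$ and a random set $Z\subset[n]$ satisfy
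\[ \P(\cE,\ E\subset G,\ X\subset Z)\le(c/n)^{|E|}\beta^{|X|}\]
for all edge sets $E$ and vertex sets $X$ that together involve at most $n/10$ vertices. Then with probability at least $\P(\cE)-\epsilon-o(1)$, the graph $G$ is $C$-sparse and $Z$ is $\zeta$-thin in it.
\end{lemma}

\begin{lemma}\label{lem-matchings}
Given $c,\epsilon>0$ there are $C,\delta>0$ such that, for every fixed $\alpha>0$, the following holds with probability at least $1-\epsilon-o(1)$ for all $\tau_k\le t\le cn$. Writing $K=G_t^{(k)}$ and $N=N_t$,
\begin{itemize}\setlength{\itemsep}{0pt}
\item[\rm(i)] $N\ge\delta n$, the graph $K$ is $C$-sparse, and $\ham(K)\le e^{(h_k(\lambda_t)+\epsilon)N}$;
\item[\rm(ii)] every spanning subgraph of $K$ of minimum degree at least $3$ that misses at most $\delta N$ edges of $K$ has at least $e^{(h_k(\lambda_t)-\epsilon)N}$ 2-matchings of deficiency at most $\alpha N$.
\end{itemize}
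\end{lemma}

Comparing the two theorems at $t=\lceil cn\rceil$ for large constants $c$, and noting from~\eqref{eq-lambda} that $\lambda_t\sim2t/n$ as $t/n\to\infty$, we get $h_k(\lambda)=\log\lambda-1+o(1)$. With this estimate, Theorem~\ref{thm-1} follows from Theorems~\ref{thm-small} and~\ref{thm-large} and Lemma~\ref{lem-h}. In both proofs below it suffices to obtain errors and failure probabilities that are $O(\epsilon)$.

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm-small}}}]
Take $C,\delta$ from Lemma~\ref{lem-matchings} and let $\alpha$ be small. Fix $n\le t\le cn$ (w.h.p.\ $\tau_k\ge n$), and let $G\sim\cG([n],p)$ with $p=t/\binom n2$. We show that with probability $1-O(n^{-5})$, if $G$ has $t$ edges and its core $K$ satisfies (i) and (ii), then $\ham(K)\ge e^{(h_k(\lambda_t)-2\epsilon)N}$. Since $\P(|E(G)|=t)\ge1/n$, a union bound over $t$ then completes the proof.

Condition on the vertex set $V$ of $K$, with $N=|V|\ge\delta n$. A set $V$ carries the core if and only if $G[V]$ has minimum degree at least $k$ and the remaining vertices can be peeled off. The second condition does not involve the pairs inside $V$. Hence $K$ is distributed as $\cG(V,p)$ conditioned on having minimum degree at least $k$.

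Call $S\subset E(K)$ \emph{removable} if $K-S$ has minimum degree at least $k$. Let $\sigma=\min\{\frac1{4k},\frac{\delta^2}{2c}\}$, and let $W(K)=\sum_S\sigma^{|S|}$, summed over removable sets. Choose a removable $S$ with probability $\sigma^{|S|}/W(K)$, and put $\Gamma=K-S$. Given $K$ and the status of all other edges, an edge lies in $S$ with probability at most $\sigma$. So if $K$ has at most $cn$ edges, then $|S|\le\delta N$ except with probability $e^{-\Omega(n)}$.

We claim that for every non-edge $uv$ of $K$,
\begin{equation}\label{eq-W}
W(K+uv)\le\big(\sigma+(1+k\sigma)^2\big)W(K)\le2W(K)\,.
\end{equation}
The removable sets of $K+uv$ that contain $uv$ contribute $\sigma W(K)$. For any other removable set $S$ of $K+uv$, all degrees in $K-S$ are at least $k$, except that $u$ and $v$ may have degree $k-1$. Restore one edge of $S$ at $u$ if needed, and then one at $v$ if needed. This gives a removable set of $K$. Each restored edge is one of exactly $k$ edges then present at its vertex, so it can be recovered in at most $k$ ways. This proves~\eqref{eq-W}.

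Given $\Gamma$, the set $S$ ranges over \emph{all} sets of non-edges of $\Gamma$, with probability proportional to $(\sigma p/(1-p))^{|S|}/W(\Gamma\cup S)$. By~\eqref{eq-W}, each non-edge lies in $S$ with probability at least $\sigma p/3$, whatever the status of the others. Revealing the pairs one at a time, we can therefore couple so that
\[ K\supset\Gamma\cup R\,,\qquad R\sim\cG(V,\delta'/N)\ \mbox{ independent of }\Gamma\,,\qquad\delta'=\sigma\delta/3\,.\]

Apply Theorem~\ref{thm-2}, with $Z=\emptyset$, to each 2-matching of $\Gamma$ of deficiency at most $\alpha N$. By Markov's inequality, with probability at least $1-2N^{-5}$ its assertion holds for at least half of them. If moreover $K$ satisfies (i) and (ii) and $|S|\le\delta N$, then at least $\frac12e^{(h_k(\lambda_t)-\epsilon)N}$ 2-matchings lie within $\sqrt\alpha N$ edges of a Hamilton cycle of $K$. For small $\alpha$, a given cycle is this close to at most $\frac12e^{\epsilon N}$ subsets of $E(K)$, and the bound follows.
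\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm-large}}}]
We will find many Hamilton cycles made of early edges, and then average over the order of the edges. Give the pairs independent labels $\omega_e$, uniform on $[0,n]$, and let $G(x)$ consist of the pairs with label at most $x$. These graphs run through the random graph process, and w.h.p.\ $G(x)$ has $(1+o(1))xn/2$ edges uniformly in $x\ge1$. Let $V(x)$ be the vertex set of the core of $G(x)$, and let $T_v=\min\{x:v\in V(x)\}$. Let each vertex $v$ \emph{select} its $k$ earliest edges in the core of $G(T_v)$, and let $\Gamma^*$ be the graph of all selected edges.

Below, $c_0$ and $C_0$ depend only on $k$, and $C$ only on $k$ and $\epsilon$. We then choose $\alpha$ small, $\zeta\le\alpha$ small, and $c_1$ large, in this order. Put $d=\alpha^{-3}$. We write $o_\alpha$ for quantities that are bounded, for large $n$, by a function of $\alpha$ tending to 0 with $\alpha$.

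\smallskip\emph{Independent edges.} Let $B=V(c_1)$. Let $\cF$ record the labels of all pairs that lie in $G(c_1)$ or are not inside $B$. Later edges inside $B$ do not affect the sets $V(x)$, so $\cF$ determines these sets and $\Gamma^*$. Given $\cF$, the other labels are uniform on $[c_1,n]$. For the moment, give fresh labels of this kind also to the edges of $G(c_1)$ inside $B$. The pairs in $B$ with label in $I=[c_1,c_1+d+1]$ then contain the union of two independent graphs $R\sim\cG(B,1/n)$ and $G'\sim\cG(B,d/n)$. W.h.p.\ at most $\log n$ of their edges have fresh labels, and the true labels of those edges are at most $c_1$.

Let $M$ be a uniformly random linear forest in $G'$ with $m=|B|-\lceil\alpha n\rceil$ edges (empty if there is none). Given $\cF$, the law of $M$ is invariant under permutations of $B$.

\smallskip\emph{Sparsity.} For large $c_0$, the event $\cE$ that every set of $\lceil n/3\rceil$ vertices spans more than $kn$ edges of $G(c_0)$ holds w.h.p. On $\cE$, peeling shows that the core of $G(c_0)-S$ has at least $n/2$ vertices whenever $|S|\le n/10$. We claim that
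\begin{equation}\label{eq-spread}
\P(\cE,\ E\subset\Gamma^*\cup M\cup R,\ X\cap B=\emptyset)\le(C_0/n)^{|E|}\beta^{|X|}
\end{equation}
whenever $E$ and $X$ lie inside such a set $S$, where $\beta\to0$ as $c_1\to\infty$.

Split $E$ among the three graphs, in one of $3^{|E|}$ ways. Given $\cF$ and $\cE$, the edges assigned to $R$ cost a factor $1/n$ each. Those assigned to $M$ cost at most $2/(|B|-|S|)\le5/n$ each, by symmetry. Assign each remaining edge to the endpoint that selects it, so that $v$ receives $a_v\le k$ edges. Condition on $G(c_0)-S$, whose core we may assume has at least $n/2$ vertices. For $v\in S$, let $T'_v\ge T_v$ be the first time $x\ge c_0$ at which $v$ has $k$ neighbors in that core. The $T'_v$ are independent, have exponential tails uniformly in $n$, and are independent of the labels inside $S$. So the remaining conditions have probability at most
\[ \prod_{v\in S\setminus X}\E\big[(T'_v/n)^{a_v}\big]\ \prod_{v\in X}\E\big[(T'_v/n)^{a_v};\,T'_v>c_1\big]\,.\]
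This gives~\eqref{eq-spread}, and shows also that $\E[T_v;\cE]=O(1)$. By Lemma~\ref{lem-sparse} and Markov's inequality, with probability $1-O(\epsilon)$ the graph $\Gamma^*\cup M\cup R$ is $C$-sparse, the set $[n]\setminus B$ is $\zeta$-thin in it, and $\sum_{e\in\Gamma^*}\omega_e\le Cn$. In particular $|B|\ge(1-\alpha)n$.

\smallskip\emph{Counting forests.} By Chernoff's inequality and a union bound, w.h.p.\ all $X,X'\subset B$ of equal size $s\ge\alpha n$ satisfy $e(X,X')\ge(1-4\sqrt\alpha)s^2d/n$ in $G'$. Build a forest of directed paths on $B$ one arc at a time. When there are $s\ge\alpha n$ paths, at least $(1-5\sqrt\alpha)s^2d/n$ arcs lead from the end of one path to the start of another. Hence the number of choices for $M$ is at least
\[ \frac{\big((1-5\sqrt\alpha)d/n\big)^m}{m!\,2^{\lceil\alpha n\rceil}}\left(\frac{|B|!}{\lceil\alpha n\rceil!}\right)^2=(d/e)^ne^{-o_\alpha n}\,.\]

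For $x\ge c_1+d+1$, apply Theorem~\ref{thm-2} on $V(x)$, with $10\alpha$ in place of $\alpha$, with $\delta=\frac12$ and with $Z=V(x)\setminus B$. Take for $\Gamma$ the union of $M$ and the edges selected by the vertices of $V(x)$. There are at most $n$ different sets $V(x)$. So by Markov's inequality, with probability $1-O(\epsilon)$ at least half of the choices for $M$ have the following property: for all these $x$, the graph $\Gamma\cup R$ has a Hamilton cycle within $\sqrt{10\alpha}\,n$ edges of $M$. Since $\sqrt\alpha\log d=o_\alpha$, for each $x$ we obtain $(d/e)^ne^{-o_\alpha n}$ distinct cycles.

\smallskip\emph{Averaging.} Let $\phi(\omega)=\one_I(\omega)+\alpha e^{-\alpha\omega}$. Each cycle $H$ just found satisfies
\[ \prod_{e\in H}\phi(\omega_e)\ge(\alpha e^{-\alpha c_1})^{\log n}\,\alpha^{\sqrt{10\alpha}\,n}\,e^{-\alpha Cn}=e^{-o_\alpha n}\,.\]
Let $\Sigma(x)$ be the sum of these products over all Hamilton cycles of the core of $G(x)$. We have shown that the event $\cA$ that $\Sigma(x)\ge(d/e)^ne^{-o_\alpha n}$ for all $x\ge c_1+d+1$ has probability $1-O(\epsilon)$.

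Let $\cF_x$ record the graph $G(x)$ and all labels greater than $x$. These $\sigma$-fields decrease with $x$. By Doob's maximal inequality, with probability $1-O(\epsilon)$ we have $\P(\cA\mid\cF_x)\ge\frac12$ for all multiples $x$ of $n^{-5}$; w.h.p.\ every $G_t$ occurs at such an $x$. Given $\cF_x$, the labels in $G(x)$ are independent and uniform on $[0,x]$. Thus, with $N=|V(x)|$,
\[ \tfrac12(d/e)^ne^{-o_\alpha n}\le\E[\Sigma(x)\mid\cF_x]\le\ham\big(G(x)^{(k)}\big)\Big(\frac{d+2}x\Big)^N,\]
and so $\ham(G(x)^{(k)})\ge(x/e)^Ne^{-o_\alpha n}$.

For the upper bound, the expected number of cycles of length $N\ge(1-\alpha)n$ in $G_t$ is at most $\frac{n!}{(n-N)!}\big(t/\binom n2\big)^N\le(\frac{2t}{en})^Ne^{o_\alpha n}$. Apply Markov's inequality and a union bound over $t$ and $N$.
\end{proof}

\section{Expansion and 2-matchings in cores}\label{sec-cores}

\subsection{Sparse graphs and alternating paths}

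\begin{proof}[\textbf{\emph{Proof of Lemma~\ref{lem-sparse}}}]
All probabilities and expectations are restricted to $\cE$, and $C$ is large. For $s\le n/C$ let $r=\lfloor Cs/\log(n/s)\rfloor+1$. Some $s$-set spans $s+r$ edges with probability at most
\[ \binom ns\binom{s^2/2}{s+r}\Big(\frac cn\Big)^{s+r}\le(e^2c)^s\Big(\frac{ecs}n\Big)^r\le(e^2c)^s\Big(\frac sn\Big)^{r/2}\le(e^2c)^se^{-Cs/4}\Big(\frac sn\Big)^{1/4}.\]
The sum over $s$ is $o(1)$, which gives (S1). The expected number of trees on $s\le n/10$ vertices is at most $n(ec)^s$, and the expected sum of squared degrees is at most $(c+c^2)n$. Markov's inequality gives (S2) and (S3); for $s>n/10$, (S2) is trivial.

Next, $\E|Z|\le\beta n$, so $|Z|\le\zeta n/10$ except with probability $\epsilon/2$. This settles thinness for connected sets larger than $n/10$. The expected number of smaller violating sets is at most $\sum_sn(2ec)^s\beta^{\zeta(s+\log n)}$, which is $o(1)$ for small $\beta$.
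\end{proof}

For $C$-sparse graphs on $N$ vertices, set $\kappa=1/(300C)$ and $g=\lfloor\kappa\log N\rfloor$. A cycle is \emph{short} if its length is at most $g$. A $C$-sparse graph is \emph{tame} if it has no short cycle, has minimum degree at least 2, and all its vertices of degree 2 lie in a set $Q$ with $|Q|\le N^{1-\kappa/5}$ such that
\begin{equation}\label{eq-Q}
\mbox{every connected set of at most $g$ vertices contains at most two vertices of $Q$.}
\end{equation}
Cutting a tour of a spanning tree into pieces shows that~\eqref{eq-Q} implies $|S\cap Q|\le2+4|S|/g$ for every connected set $S$.

\begin{claim}\label{clm-prune}
Let $\Gamma$ be $C$-sparse with minimum degree at least $3$, and let $N$ be large. Delete one edge from each short cycle, and let $Q$ be the set of endpoints of the deleted edges. The resulting graph is tame, and~\eqref{eq-Q} holds in every $C$-sparse supergraph of $\Gamma$ on the same vertices.
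\end{claim}
\begin{proof}
By (S1), a connected subgraph on at most $4g$ vertices of a $C$-sparse graph has at most one cycle. Hence no connected set of at most $g$ vertices meets two short cycles. This gives~\eqref{eq-Q} and the degree conditions. The neighborhoods of radius $\lfloor g/3\rfloor$ of the short cycles are disjoint, and each consists of its cycle with trees attached. So each has at least $2^{\lfloor g/3\rfloor}$ vertices, which bounds $|Q|$.
\end{proof}

\begin{claim}\label{clm-growth}
There are $\gamma,L>0$, depending only on $C$, such that the following holds for large $N$. Let $M$ be a 2-matching in a tame graph, let $W$ be a nonempty set of unsaturated vertices, and let $r=L\log(2N/|W|)$. Then either there is an augmenting path of length at most $r$, or at least $\gamma N$ vertices are reached from $W$ by alternating paths of even length at most $r$.
\end{claim}
\begin{proof}
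Grow a forest from the roots $O_0=W$. In round $i$, first attach as \emph{inner} vertices all new vertices joined to $O_{i-1}$ by an edge outside $M$. Then attach as \emph{outer} vertices all new $M$-neighbors of these; they form $O_i$. Let $S_i$ be the vertex set after round $i\ge1$. Unless we find an augmenting path, all inner vertices are saturated and no edge outside $M$ joins two roots.

Suppose that $S_i$ has $n_W$ roots, $n_I$ inner vertices and $n_O\le2n_I$ outer vertices, and spans $|S_i|+x$ edges. Put $b=|O_i|+|Q\cap S_i|$. Within $S_i$, inner vertices have degree at least 3. All other vertices have degree at least 2, except that those in $O_i\cup Q$ may have degree 1. Thus $n_I\le2x+b$. Counting the edges outside $M$ at the roots gives $|S_i|+x\ge2n_W-b$. Therefore
\[ |S_i|\le x+b+2(n_I+n_O)\le13x+7b\,.\]
By (S1) and (S3) there is $\gamma>0$ such that $|S_{i-1}|\le10\gamma N$ implies $x\le|S_i|/100$, and hence $b\ge|S_i|/9$. If also
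\begin{equation}\label{eq-fewQ}
|Q\cap S_i|\le|S_i|/90\,,
\end{equation}
then $|O_i|\ge|S_i|/10$. So under~\eqref{eq-fewQ}, the size of the forest grows by a factor of at least $10/9$ per round until it first exceeds $10\gamma N$, and at that point $|O_i|\ge\gamma N$. (If $|W|>10\gamma N$ there is nothing to prove.)

If $|W|\ge90|Q|$, then~\eqref{eq-fewQ} always holds. Otherwise $\log(2N/|W|)=\Omega(\log N)$, and we may replace $W$ by one of its vertices. The first ten rounds then explore a tree containing at most two vertices of $Q$. In these rounds $|O_{i+1}|\ge2|O_i\setminus Q|$, while $|O_1|\ge4$, or $|O_1|\ge2$ if the root is in $Q$. Hence $|S_{10}|\ge200$. Since $S_i$ is connected, \eqref{eq-fewQ} holds for all $i\ge10$.
\end{proof}

\subsection{The cavity equation}

For $\eta>0$ let $\Xi_\eta(K)=\sum_M\eta^{\df M}$, summed over the 2-matchings of $K$, and let $\P_\eta$ be the corresponding probability measure. For $\eta\ge0$ and $y=(y_1,\ldots,y_m)$ with $m\ge2$, put
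\[ \Psi_\eta(y)=\eta^2+\eta e_1(y)+e_2(y)\,,\qquad T_\eta(y)=\frac{\eta+e_1(y)}{\Psi_\eta(y)}\,.\]
The function $T_\eta(y)$ is homogeneous of degree $-1$ in $(\eta,y)$. Differentiating $1/T_\eta=\eta+e_2/(\eta+e_1)$ shows that it is strictly decreasing in $\eta$ and in each $y_i$ when $y>0$. If $y_{(2)}$ is the second largest entry of $y$, then monotonicity and the bound $e_2\le my_{(2)}e_1$ give
\begin{equation}\label{eq-second}
y_{(2)}/2\le1/T_\eta(y)\le\eta+my_{(2)}\,.
\end{equation}
Let $\mathbb T_\lambda$ be the Galton--Watson tree in which the root has $D$ children and every other vertex has $\hat D$ children.

\begin{theorem}[Salez~\cite{Sal}]\label{thm-salez}
Fix $\eta,\lambda>0$. Consider the recursion that assigns to each non-root vertex of $\mathbb T_\lambda$ the function $T_\eta$ of the values at its children. Almost surely it has a unique solution, which is the limit of its iterates from any nonnegative initial values. Let $\mu_\eta$ be the law of the value at a vertex. If $C$-sparse graphs $K$ converge locally to $\mathbb T_\lambda$, then the empirical law of the edge marginals $\P_\eta(e\in M)$ converges to the law of $YY'/(1+YY')$, where $Y,Y'\sim\mu_\eta$ are independent.
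\end{theorem}

This is the case of 2-matchings with activity $\eta^{-2}$ in Theorems~3 and~4 of the arXiv version of~\cite{Sal}, with the messages multiplied by $\eta$. Theorem~4 there is stated for the mean of the marginals. Its proof (Lemma~4) gives their law as well, since it traps the messages between consecutive iterates under every boundary condition.

In particular, $\mu_\eta$ is the only solution of $Y\overset d=T_\eta(Y_1,\ldots,Y_{\hat D})$, and it therefore depends continuously on $\lambda$. For a solution with $\eta\ge0$, let $\hat Y_i=T_\eta(Y_j:j\le D,\,j\ne i)$ and $x_i=Y_i\hat Y_i/(1+Y_i\hat Y_i)$. Then $x_i$ is the probability that $i\in J$, when $J\subset[D]$ with $|J|\le2$ is drawn with weight $\eta^{2-|J|}\prod_{j\in J}Y_j$. Let $d=\E D$. Since $\hat D+1$ is the size-biased version of $D$,
\begin{equation}\label{eq-sym}
\E\sum_{i\le D}F(Y_i,\hat Y_i)=d\,\E F(Y_1,Y_2)
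\end{equation}
for integrable $F$. In particular, the left side is unchanged when the arguments of $F$ are swapped. The same is true for two solutions that are coupled so as to satisfy their recursions jointly. Define
\[ h_{k,\eta}(\lambda)=\E\log\Psi_\eta(Y_1,\ldots,Y_D)-\tfrac d2\,\E\log(1+Y_1Y_2)\,,\qquad Y_i\sim\mu_\eta\,.\]

\begin{claim}\label{clm-bethe}
In the setting of Theorem~\ref{thm-salez}, $N^{-1}\log\Xi_\eta(K)\to h_{k,\eta}(\lambda)$.
\end{claim}
\begin{proof}
The derivative of the left side in $\log\eta$ is $N^{-1}\E_\eta\df M\in[0,2]$, which tends to $2-\E\sum_ix_i$. For the right side, use the same tree for all $\eta$. By monotonicity and homogeneity, changing $\log\eta$ by $s$ changes each $\log Y$ by at most $|s|$. The first-order effects of the changes in the $Y_i$ on the two terms of $h_{k,\eta}$ cancel, by~\eqref{eq-sym}, and the second-order effects are $O(s^2)$. So the derivative is $\E[\partial\log\Psi_\eta/\partial\log\eta]=2-\E\sum_ix_i$ as well. Finally, as $\eta\to\infty$ both sides are $2\log\eta+o(1)$, uniformly in $N$, because $Y\le1/\eta$ and $1\le\Xi_\eta/\eta^{2N}\le(1+\eta^{-2})^{|E(K)|}$.
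\end{proof}

We now let $\eta$ tend to 0. Log-concavity of the degree law plays a similar role for matchings in~\cite{BF}, and the Schwarzian derivative is used as in~\cite{Sin}.

\begin{claim}\label{clm-tight}
Along any sequence with $\eta\to0$ and $\lambda$ converging in $(0,\infty)$, the variables $\log Y$ with $Y\sim\mu_\eta$ are uniformly integrable. Also, $\E|\log Y|<\infty$ for every solution of~\eqref{eq-rde} on $(0,\infty)$.
\end{claim}
\begin{proof}
Let $f(s)=\P(\bin(\hat D,s)\le1)$, for the limiting value of $\lambda$. This is a decreasing bijection of $[0,1]$; let $s_*$ be its fixed point. Up to a positive constant, $-f'(s)$ equals
\[ s\,e^{\lambda(1-s)}\,\P\big(\Po(\lambda(1-s))\ge k-3\big)\,.\]
The last factor is 1 or a Gamma distribution function of $\lambda(1-s)$, so it is log-concave. Hence $u=\log|f'|$ satisfies $u''<0$, and the Schwarzian derivative $u''-\frac12(u')^2$ of $f$ is negative. This property is preserved under composition, and for $\varphi=f\circ f$ it says that $(\varphi')^{-1/2}$ is strictly convex. So $\varphi'=1$ at no more than two points, and by Rolle's theorem the only fixed points of $\varphi$ are $0,s_*,1$. As $\varphi'(1)=0$, on $(s_*,1)$ we have $\varphi(s)>s$, that is, $f<f^{-1}$.

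Let $\psi(s)=\E\min\{2,\bin(D,s)\}$, so that $\psi'=df$. Then
\[ 2-\psi(s_*)=d\int_{s_*}^1f<d\int_{s_*}^1f^{-1}=\psi(s_*)-ds_*^2\,.\]
Since $\psi(s_*)=ds_*^2+2\P(\bin(D,s_*)\ge3)$, this means that
\begin{equation}\label{eq-over}
ds_*^2+4\,\P(\bin(D,s_*)\ge3)>2\,.
\end{equation}

Let $\mu$ be a subsequential limit of $\mu_\eta$ on $[0,\infty]$, and put $a=\mu(\{\infty\})\le b=\mu((0,\infty])$. By~\eqref{eq-second}, $a=f(b)$ and $b=f(a)$. So either $(a,b)=(0,1)$ or $a=b=s_*$. Suppose the latter, so that $\mu$ is supported on $\{0,\infty\}$. By~\eqref{eq-sym},
\[ 2\ge\E\sum_ix_i\ge\E\sum_ix_i\one\{Y_i>1,\hat Y_i>1\}+2\,\E\sum_ix_i\one\{Y_i>1,\hat Y_i\le1\}\,.\]
The first term on the right tends to $ds_*^2$. If at least three of the $Y_i$ tend to $\infty$ and the others to 0, then all $\hat Y_i$ tend to 0 and the last sum tends to 2. This contradicts~\eqref{eq-over}. Thus the laws $\mu_\eta$ are tight in $(0,\infty)$.

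Let $U(s)=\P(Y>s)$. Applying both bounds in~\eqref{eq-second}, we get for large $s$ and a constant $A\ge1$,
\[ U(s)\le2\,\P(Y<2/s)\le2\,\P(\hat D>s^{1/4})+2\,\E[\hat D^2]\,U(s^{2/3})^2\le A/s+A\,U(s^{2/3})^2\,.\]
By tightness there is a large $s_0$ with $2AU(s_0)\le\frac12$ along the whole sequence. For a small $\nu>0$, the bound $2AU(s)\le s^{-\nu}$ then holds on $[s_0,s_0^{3/2}]$, and the last display extends it inductively to all $s\ge s_0$. So $Y$ and $1/Y$ have uniformly polynomial tails. This last argument applies also to a solution with $\eta=0$.
\end{proof}

The next proof uses the concavity of the Bethe entropy, whose analogue for perfect matchings is due to Vontobel~\cite{Von}.

\begin{proof}[\textbf{\emph{Proof of Lemma~\ref{lem-h}}}]
By Claim~\ref{clm-tight}, every subsequential limit of $\mu_\eta$ solves~\eqref{eq-rde}, so a solution exists.

Fix $m\ge3$. For $\theta\in\mathbb R^m$, draw a pair $\{i,j\}\subset[m]$ with weight $e^{\theta_i+\theta_j}$, and let $x$ be the vector of marginals. As in any exponential family, $\theta\mapsto x$ is a diffeomorphism from $\mathbb R^m$ modulo constants onto $\{x\in(0,1)^m:\sum_ix_i=2\}$, and the entropy $S(x)$ of the pair has gradient $-\theta$. Let
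\[ B(x)=S(x)-\tfrac12\sum_iH(x_i)\,,\]
where $H$ is the binary entropy. Then $\nabla B=\frac12(\hat\theta-\theta)$, where $\theta_i+\hat\theta_i=\log\frac{x_i}{1-x_i}$.

Let $\Sigma$ be the covariance matrix of the indicator vector of the pair, and let $\Delta$ be its diagonal part. The rows of $\Sigma$ sum to zero, and its off-diagonal entries are negative because $T_0$ is strictly decreasing. So $\Sigma$ is the Laplacian of a weighted complete graph. This graph is not bipartite, so the eigenvalues of $\Delta^{-1/2}\Sigma\Delta^{-1/2}$ lie in $[0,2)$. The second derivative of $B$ in a direction $\Sigma w\ne0$ is therefore
\[ -w^T\Sigma w+\tfrac12w^T\Sigma\Delta^{-1}\Sigma w<0\,.\]
Thus $B$ is strictly concave. Also $\liminf B\ge0$ at the extreme points of its domain, which are 0/1-vectors. It follows that $B>0$. For a solution of~\eqref{eq-rde}, take $m=D$ and $\theta_i=\log Y_i$, so that $\hat\theta_i=\log\hat Y_i$. We have $S(x)=\log e_2(Y)-\sum_ix_i\theta_i$ and $H(x_i)=\log(1+Y_i\hat Y_i)-x_i(\theta_i+\hat\theta_i)$. By~\eqref{eq-sym}, the right side of~\eqref{eq-h} equals $\E B(x)$, which is positive.

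Now let $Y$ and $Y'$ be two solutions. The joint recursion acts continuously on the compact convex set of their couplings, so by the Schauder--Tychonoff theorem it fixes one. Under this coupling, the symmetry in~\eqref{eq-sym} gives
\[ \E\big\langle x-x',\nabla B(x)-\nabla B(x')\big\rangle=\tfrac12\,\E\sum_i(x_i-x_i')\big((\hat\theta_i-\hat\theta'_i)-(\theta_i-\theta'_i)\big)=0\,.\]
By strict concavity, $x=x'$ almost surely. So the independent ratios $Y_i/Y'_i$ are all equal, and hence equal to a constant. As $T_0$ is homogeneous of degree $-1$, this constant is 1.

Uniqueness and Claim~\ref{clm-tight} show that $\mu_\eta$ and $h_{k,\eta}$ converge to their counterparts at $\eta=0$ along every sequence as in that claim. Hence the convergence is uniform for $\lambda$ in compact sets, and $h_k$ is continuous.
\end{proof}

\subsection{Almost perfect 2-matchings in the core}

A local limit cannot detect whether a graph is almost bipartite, so we check this separately.

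\begin{claim}\label{clm-bip}
Given $C,\gamma>0$ there is $\gamma'>0$ such that the following holds. Let $K$ be a uniformly random graph on $V$ with given degrees, all at least $3$ and satisfying {\rm(S3)}. With probability $1-e^{-\Omega(N)}$, all disjoint $A,B\subset V$ with $|A|\ge\gamma N$ satisfy $e(A,V\setminus B)+e(B,V\setminus A)\ge\gamma'N$.
\end{claim}
\begin{proof}
We may use the configuration model, which by (S3) is simple with probability bounded away from zero~\cite{Jan09}. Given a violating pair, call an edge \emph{bad} unless it joins $A$ to $B$ or avoids $A\cup B$. There are at most $\gamma'N$ bad edges, so their set of half-edges can be chosen in $e^{\xi N}$ ways, where $\xi\to0$ as $\gamma'\to0$. Fix this set and the number $a\ge\gamma N$ of edges between $A$ and $B$. Let $2a+w$ be the number of other half-edges, of which $d_v$ are at $v$, and put $q=a/(2a+w)\in[\gamma/C,\frac12]$. A compatible pair $(A,B)$ occurs with probability at most
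\[ \frac{a!\,(w-1)!!}{(2a+w-1)!!}\le N^{O(1)}q^a(1-2q)^{w/2}=N^{O(1)}\prod_{v\in A\cup B}q^{d_v/2}\prod_{v\notin A\cup B}(1-2q)^{d_v/2}\,.\]
The sum over $(A,B)$ is at most $N^{O(1)}\prod_v\big(2q^{d_v/2}+(1-2q)^{d_v/2}\big)$. Each factor is at most 3. All but $2\gamma'N$ of them have $d_v\ge3$, and are then at most $1-(2-\sqrt2)q$. The claim follows for small $\gamma'$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Lemma~\ref{lem-matchings}}}]
By~\cite{PSW}, w.h.p.\ every nonempty core in the process has $\Omega(n)$ vertices. By Lemma~\ref{lem-sparse}, applied to $G_{\lceil(c+1)n\rceil}$ with $Z=\emptyset$, with probability at least $1-\epsilon-o(1)$ all cores up to that time are $C$-sparse. We work on this event.

Given its vertex set and degrees, the core at a fixed time is uniformly distributed. When $2t/n$ tends to a constant larger than $c_k$, its empirical degree law converges to that of $D$, by Cain and Wormald~\cite{CW}. It therefore converges locally, in probability, to the corresponding tree $\mathbb T_\lambda$ (see~\cite{Hof}). Now take a fine grid of such times. The cores are nested, and their order is known at the grid times and at $\tau_k$. So every nonempty core is obtained from the core at the next grid time by deleting a small proportion of its vertices and, by (S3), of its edges. This affects a small proportion of the balls of any fixed radius. Hence the local convergence is uniform over $\tau_k\le t\le cn$. By compactness, Theorem~\ref{thm-salez} and Claim~\ref{clm-bethe} hold uniformly in this range, for each fixed $\eta$. As $\ham(K)\le\Xi_\eta(K)$, taking $\eta$ small proves~(i).

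For (ii), take $\gamma$ from Claim~\ref{clm-growth} and $\gamma'$ from Claim~\ref{clm-bip}, whose conclusion holds w.h.p.\ for all the cores. Let $x_e=\P_\eta(e\in M)$. By Claim~\ref{clm-tight} there is $\xi>0$ such that, for every small $\eta$ and for large $n$, at most $\gamma'N/4$ edges have $x_e\notin[\xi,1-\xi]$. Put $\rho=\xi\gamma'/16$ and let $\delta<\rho/2$ be small. Since $\sum_ix_i=2$ at $\eta=0$, we can fix $\eta<1$ so small that also
\begin{equation}\label{eq-eta}
\E_\eta\df M\le\delta N/2\qquad\mbox{and}\qquad\Xi_\eta(K)\ge2e^{(h_k(\lambda_t)-\epsilon/2)N}\,.
\end{equation}
Let $A,B\subset V=V(K)$ be disjoint, with $|A|\ge\gamma N$. Comparing the sums of $x_e$ at the vertices of $A$ and of $B$ gives
\begin{equation}\label{eq-hall}
e(A,V\setminus B)+2|B|-2|A|\ge\sum_{A\times(V\setminus B)}(1-x_e)+\sum_{B\times(V\setminus A)}x_e-\E_\eta\df M\ge4\rho N\,,
\end{equation}
where the sums run over ordered adjacent pairs. Let $\Gamma$ be a subgraph as in (ii), and let $\Gamma_1\subset\Gamma$ be the tame graph given by Claim~\ref{clm-prune}. In $\Gamma_1$, the left side of~\eqref{eq-hall} is still at least $2\rho N$.

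We claim that a 2-matching $M\subset\Gamma_1$ of deficiency $j\ge\alpha N$ has an augmenting path of length $O(\log(4N/j))$, with a constant that depends only on $C$ and $\rho$ (compare~\cite{LN}). Suppose not. Let $A_i$ be the set of vertices reached from the unsaturated ones by alternating walks of even length at most $2i$. Let $B_i$ be the set reached by such walks of odd length at most $2i+1$. Alternating walks of bounded length are paths, as $\Gamma_1$ has no short cycles. So, as long as there is no augmenting path of length at most $4i+1$, the set $B_i$ is saturated and disjoint from $A_i$. All edges from $A_i$ to $V\setminus B_i$ are in $M$, and all $M$-edges from $B_i$ end in $A_{i+1}$. Therefore, in $\Gamma_1$,
\[ e(A_i,V\setminus B_i)+2|B_i|\le2|A_i|+2|A_{i+1}\setminus A_i|\,.\]
By Claim~\ref{clm-growth}, $|A_i|\ge\gamma N$ once $i\ge L\log(4N/j)$. From then on $A_i$ gains $\rho N$ vertices in each step, which cannot go on for more than $1/\rho$ steps. This proves the claim.

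By~\eqref{eq-eta} and Markov's inequality, $K$ has at least $e^{(h_k(\lambda_t)-\epsilon/2)N}$ 2-matchings of deficiency at most $\delta N$. Restrict each of them to $\Gamma_1$, and augment it until its deficiency is at most $\alpha N$. This changes at most $2\delta N+\sum_{j\le4\delta N}O(\log(4N/j))=O(\delta\log(1/\delta))N$ edges. For small $\delta$, at most $e^{\epsilon N/2}$ of them give the same result, and (ii) follows.
\end{proof}

\section{From 2-matchings to Hamilton cycles}\label{sec-ham}

This section proves Theorem~\ref{thm-2}. Let $V_0=V\setminus Z$; we may assume that $|Z|\le\zeta N$. The graph $R$ contains the union of independent graphs $R_0,R_1,R_2\sim\cG(V_0,\frac\delta{3N})$, which we reveal gradually. If $\Gamma$ together with the revealed edges ever fails to be $C$-sparse, or $Z$ fails to be $\zeta$-thin in it, there is nothing to prove and we stop. After $C,\delta,\alpha$, we choose constants in the order
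\[ \theta,\quad\delta_1,\quad\ell_0,\quad\beta,\quad\ell,\quad\gamma_1,\quad\zeta\,,\]
with $\theta,\ell_0,\ell$ sufficiently large and the others sufficiently small.

\subsection{A 2-factor without short cycles}

Reveal $R_0$, apply Claim~\ref{clm-prune} to $\Gamma\cup R_0$, and call the result $\Gamma_1$. Except with probability $e^{-\Omega(N)}$, at least $\xi N$ vertices have degree greater than $\ell$ in $R_0$, where $\xi=\xi(\ell,\delta)>0$. They have degree at least $\ell$ in $\Gamma_1$. The 2-matching $M\cap\Gamma_1$ has deficiency at most $2\alpha N$. We complete it to a 2-factor, adding edges of $R_1$ to $\Gamma_1$ when needed. Up to an event of probability $e^{-\Omega(N)}$, we may regard $R_1$ as supplying $\delta N/10$ independent uniform pairs in $V_0$.

Suppose that the current deficiency is $j\ge2$. Apply Claim~\ref{clm-growth} to the set of unsaturated vertices. Unless it gives an augmenting path, there are $\gamma N$ vertices $x$ to which one unit of deficiency can be moved by switching along an alternating path. For each such $x$, make this switch and apply the claim to the vertices that carry the other $j-1$ units. If an augmenting path appears at any point, use it. Otherwise we obtain $\gamma^2N^2$ ordered pairs $(x,y)$ such that, if $x$ and $y$ are distinct and nonadjacent, adding the edge $xy$ lets us reduce the deficiency by 2. In all cases $O(\log(4N/j))$ edges are changed.

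By (S2), only $o(N^2)$ pairs are at distance at most $g$ in $\Gamma_1$. So with probability at least $\gamma^2/2$, the next random pair is one of the pairs above and is at distance greater than $g$. Add the first such pair to $\Gamma_1$. By Claim~\ref{clm-prune}, the graph remains tame. We need at most $\alpha N$ successes. For small $\alpha$, with probability $1-e^{-\Omega(N)}$ we therefore reach a 2-factor $F$ of a tame graph $\Gamma_1$, with
\begin{equation}\label{eq-F}
|F\triangle M|=O(\alpha\log(1/\alpha))N\,,
\end{equation}
where the constant depends only on $C$. From now on $\Gamma_1$ and $F$ are fixed. The cycles of $F$ are longer than $g$, so their number $J$ is at most $N/g$.

\subsection{Rotations and targets}

A \emph{state} consists of a path $P$ and a family of cycles of $F$ that together partition $V$. Its \emph{level} is one more than the number of these cycles. One end of $P$ is the \emph{anchor} $a$ and the other is the \emph{tip} $x$.

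A \emph{move} along an edge $xw\notin P$ adds $xw$ and deletes an edge $ww'$. If $w\in P$, then $w'$ is the neighbor of $w$ on $P$ in the direction of $x$. Otherwise $w'$ is a neighbor of $w$ on its cycle, and this cycle becomes part of the path. The result is a state of no higher level, with the same anchor and with tip $w'$. These are the rotations and extensions of P\'osa~\cite{Posa}.

A \emph{run} is a sequence of moves, each along an edge of $\Gamma_1$ other than the edge just deleted. A tip outside $Q$ has at least three edges in $\Gamma_1$, so a run can be continued whenever the tip is outside $Q$. The edges added and deleted in a run form a non-backtracking walk. All arbitrary choices are made by a fixed rule.

The next claim shows that many edges at the tip would yield progress. Its proof uses virtual edges, as in~\cite{Ana}.

\begin{claim}\label{clm-target}
Let $\Gamma_2\supset\Gamma_1$ be a $C$-sparse graph on $V$ in which~\eqref{eq-Q} holds, $Z$ is $\zeta$-thin, and a set $X$ is $\frac1{100}$-thin. Consider a state of level $j$ in $\Gamma_2$ with tip $x$, whose anchor $a$ has degree at least $\ell$ in $\Gamma_1$.
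\begin{itemize}\setlength{\itemsep}{0pt}
\item[\rm(i)] If $j\ge2$, let $j'=\min\{j-1,\lfloor\gamma_1N/g\rfloor\}$. There are at least $\ell gj'/4$ vertices $y\in V_0$, and distinct vertices $z(y)\in V_0\setminus X$, such that $\Gamma_2+xy$ contains a state of lower level with anchor $a$ and tip $z(y)$. This state differs from the given one in at most $4\ell+2$ edges.
\item[\rm(ii)] If $j=1$, there are at least $\ell g/30$ vertices $y\in V_0$ such that $\Gamma_2+xy$ has a Hamilton cycle differing from $P$ in at most $g$ edges.
\end{itemize}
\end{claim}

We call these vertices $y$ the \emph{targets} of the state.

\begin{proof}
(i) Take an arc with $g$ vertices on each of $j'$ cycles of the state, and take $\lfloor g/2\rfloor$ disjoint edges in each arc. Put $q=gj'$. For each chosen edge $uv$, attempt the following, starting from the given state.

Delete $uv$ and add a virtual edge $xv$, which gives a path from $a$ to $u$. Perform a run of $\ell$ moves from the tip $u$, beginning with an edge outside $F$, and let $z_1,\ldots,z_\ell$ be the successive tips. For each $i\le\ell$, take the path from $a$ to $z_i$ and replace the virtual edge $xv$ by a virtual edge $az_i$. This gives a path from $x$ to $v$. With $x$ as the anchor, perform a run of $i$ moves from $v$, beginning with an edge outside $F$ that is the same for all $i$. Let $y_i$ be the last tip. Replacing $az_i$ by $xy_i$ now gives a path from $a$ to $z_i$. Provided that no move deleted a virtual edge, this is a state as required, with $z(y_i)=z_i$.

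To see that most attempts succeed, we record them in a graph $H\subset\Gamma_2$. Initially $H$ consists of the arcs and the isolated vertices $a$ and $x$. Process the edges $uv$ in turn, putting into $H$ each edge that a run adds or deletes. Abandon the attempt as soon as
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(a)] a run traverses an edge not yet in $H$ and arrives at a vertex already in $H$; or
\item[(b)] the initial edge at $u$ or at $v$ was put into $H$ by an earlier attempt; or
\item[(c)] a tip lies in $Q$.
\end{itemize}
Until this happens, the run from $u$ traces a path of new vertices. The runs from $v$ trace a tree of further new vertices, and they move away from its root because they do not backtrack. In particular no run returns to an end of a virtual edge, so no virtual edge is deleted. In a completed attempt, $z_i$ and $y_i$ lie at depth $2i$ in the path and in the tree, respectively. Thus all vertices $y_i,z_i$ of all completed attempts are distinct.

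At the end $H$ has at most $2\ell^2q\le2\ell^2\gamma_1N$ vertices. By (S1) and the choice of $\gamma_1$, we have $|E(H)|-|V(H)|\le q/100$. This difference starts at $-(j'+2)$, increases by 1 at each event (a), and is otherwise unchanged. So (a) occurs at most $q/100+j'+2$ times. An edge causing (b) entered an arc in an earlier event (a), so (b) occurs no more often than (a). Events (c) involve distinct vertices of $Q\cap V(H)$. As $H$ has at most $j'+2$ components, their number is at most $2(j'+2)+8\ell^2q/g=o(q)$. Hence at least $q/3$ attempts are completed, and they give at least $\ell q/3$ pairs $(y_i,z_i)$.

The arcs, together with the paths traced from $u$ in completed attempts, form $j'$ connected sets with at most $2\ell q$ vertices in total. So at most $(2\ell q+j'\log N)/100\le\ell q/25$ of the $z_i$ lie in $X$, provided that $\ell\ge1/\kappa$. Also $|Z\cap V(H)|\le\zeta(2\ell^2q+(j'+2)\log N)\le q$. At least $\ell q/4$ pairs remain.

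(ii) Regard $x$ as the anchor and $a$ as the tip. For each of $\ell-1$ edges of $\Gamma_1\setminus P$ at $a$, attempt a run of $\lfloor g/10\rfloor$ moves beginning with this edge. Record the runs as above, starting from the graph $H$ with isolated vertices $a$ and $x$. Now $|V(H)|\le\ell g/5+2$, so (S1) gives $|E(H)|-|V(H)|\le C\kappa\ell=\ell/300$. Each of (a) and (b) therefore occurs at most $\ell/300+2$ times. By~\eqref{eq-Q}, at most two runs reach a new tip in $Q$. So at least $\ell/2$ runs are completed, and they give at least $\frac\ell2\lfloor g/10\rfloor$ distinct tips. At most $\zeta(\ell g+2\log N)$ of these lie in $Z$. Each of the others is joined to $x$ by a Hamilton path, and is a target.
\end{proof}

\subsection{The search}

Give every vertex of $V_0$ two \emph{slots}. Independently, each slot is \emph{open} with probability $\delta_1$, and an open slot has a uniformly random \emph{head} in $V_0$. The edges from the open slots to their heads can be coupled to lie in $R_2$. Indeed, give each slot a Poisson number of heads, with mean $-\log(1-\delta_1)$, and keep only the first. We \emph{examine} a slot to learn whether it is open, and reveal its head only later.

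We maintain a \emph{pool} of states. Each of them has an anchor of degree at least $\ell$ in $\Gamma_1$, and has its own open slot at its tip, whose head is unrevealed. To begin, choose $\lceil\sqrt N\rceil$ edges $ax$ of $F$, with distinct $x\in V_0$ and with $a$ of degree at least $\ell$. Deleting any one of them from $F$ gives a state of level $J$. Examine the first slots of these tips, and put into the pool the states whose slots are open. With probability at least $1-N^{-10}$, there are at least $N^{1/3}$ of them.

Let $\Gamma_2$ be $\Gamma_1$ together with the slot edges revealed so far, and let $X$ be the set of vertices whose second slot has been examined. We halt if the pool is empty, if $X$ is not $\frac1{100}$-thin in $\Gamma_2$, or after $\lfloor\beta N\rfloor$ steps. Until then Claim~\ref{clm-target} applies, with~\eqref{eq-Q} supplied by Claim~\ref{clm-prune}. One step consists of the following.

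\begin{enumerate}\setlength{\itemsep}{0pt}
\item Remove a state of least level $j$ from the pool, and let $x$ be its tip. Determine its targets. Let $U$ consist of $Z$, $Q$, all vertices with an examined slot, and all heads revealed so far. Then reveal the head $y$ of the slot of the state.
\item If $y$ is at distance greater than $2\ell_0$ from $U$ in $\Gamma_1$, move along $xy$ and continue with a run of $\ell_0-1$ moves. Examine the first slots of the $\ell_0$ tips obtained. If at least two are open, put two of the corresponding states into the pool; we then say that the step \emph{branches}.
\item If $y$ is a target and $j=1$, halt with a Hamilton cycle. If $y$ is a target and $j\ge2$, examine the second slot of $z(y)$. If it is open, put the state given by Claim~\ref{clm-target} into the pool.
\end{enumerate}

The walk traced in item 2 stays away from $Q$ and from the earlier slot edges. It is thus a non-backtracking walk from $y$ in $\Gamma_1$, and hence a path. So its tips are distinct, and their slots are unexamined. We have $|U|\le(\zeta+(\ell_0+2)\beta+o(1))N$. By (S3) and the choice of $\beta$ and $\zeta$, the head $y$ is far from $U$ with probability at least $0.95$. By the choice of $\ell_0$, we have $\P(\bin(\ell_0,\delta_1)\ge2)\ge0.95$. Hence, given the past, each step branches with probability at least $0.9$. Comparison with a biased random walk shows that the pool ever becomes empty with probability at most $9^{-N^{1/3}}$.

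\begin{claim}\label{clm-thin}
With probability at least $1-N^{-10}$, the set $X$ remains $\frac1{100}$-thin in $\Gamma_2$.
\end{claim}
\begin{proof}
Clearly $|X|\le\beta N\le N/100$. A connected set $S$ of $s$ vertices in $\Gamma_2$ splits into $r+1$ sets that are connected in $\Gamma_1$, joined in a tree by $r$ slot edges, for some $r\ge0$. Parts of sizes $s_0,\ldots,s_r$ can be joined in $s^{r-1}\prod_is_i$ ways, and each joining edge can come from four slots. By (S2), the number of such structures is at most
\[ \frac{4^rs^{r-1}}{(r+1)!}\sum_{s_0+\cdots+s_r=s}\ \prod_{i=0}^rs_iNC^{s_i}\le N(4N)^r(4eC)^s\,.\]
A given structure is present with probability at most $(2\delta_1/N)^r$. Condition on this event. At most $r$ steps use its slots. In every other step the head is still uniform and $y\mapsto z(y)$ is injective, so a vertex of $S$ is added to $X$ with probability at most $2s/N$. If $2\beta e^\theta\le1$, the conditional expectation of $e^{\theta|S\cap X|}$ at the end is therefore at most $e^{\theta r+s}$. By Markov's inequality, the failure probability is at most
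\[ \sum_{s\ge1}\sum_{r\ge0}N\,(8\delta_1e^\theta)^r\,(4e^2C)^s\,e^{-\theta(s+\log N)/100}\,.\]
This is at most $N^{-10}$ when $\theta$ is large in terms of $C$ and $16\delta_1e^\theta\le1$.
\end{proof}

\begin{claim}\label{clm-time}
With probability at least $1-N^{-10}$, the search is not stopped by the limit on the number of steps.
\end{claim}
\begin{proof}
By Claim~\ref{clm-target}, in a step at level $j$, item 3 produces a Hamilton cycle or a pool state of lower level with probability at least
\[ p_j=\frac{\delta_1\ell g}{30N}\min\{j,\,\gamma_1N/g\}\,.\]
This progress can be lost when later steps fail to branch, so we measure it by a potential. Let $\rho(j)=\prod_{i=1}^j(1+p_1/p_i)$. Then $\rho(J)\le(J+1)e^{1/\gamma_1}\le N$, and
\[ p_j\big(\rho(j)-\rho(j-1)\big)=p_1\rho(j-1)\ge p_1\rho(j)/2\,.\]
List the levels in the pool as $j_1\le j_2\le\cdots$, followed by infinitely many copies of $J$, and put
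\[ \Phi=\sum_{i\ge1}2^{-i}\rho(j_i)\,.\]
Set $\Phi=0$ once the search has halted for a reason other than the step limit. Adding a state or lowering a level does not increase $\Phi$.

Consider a step at level $j=j_1$, and note that $\Phi\ge\rho(j)$. Count the states added in item 2 as having level $j$. After item 2 the potential $\Phi'$ equals $(\Phi+\rho(j))/2$ if the step branches, and $2\Phi-\rho(j)$ otherwise. So $\E\Phi'\le\Phi-0.35(\Phi-\rho(j))$. If item 3 succeeds, the potential drops further, to at most
\[ \tfrac12\big(\rho(j-1)+\Phi'\big)\le\Phi'-\tfrac12\big(\rho(j)-\rho(j-1)\big)\,.\]
Its expectation after the step is therefore at most
\[ \Phi-0.35\big(\Phi-\rho(j)\big)-p_1\rho(j)/4\le(1-p_1/4)\,\Phi\,.\]
While the search is running, $\Phi\ge1$. So it is still running after $\lfloor\beta N\rfloor$ steps with probability at most $2N\exp(-\beta\delta_1\ell g/120)$, which is at most $N^{-10}$ by the choice of $\ell$.
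\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm-2}}}]
Except with probability $O(N^{-10})$, either the sparsity or thinness hypothesis fails, or the search finds a Hamilton cycle $H$. In the sequence of states leading from $F$ to $H$, item 2 is used at most $\beta N$ times, and changes at most $2\ell_0$ edges each time. Item 3 lowers the level at most $J$ times and closes the cycle once. Hence
\[ |H\triangle F|\le1+2\ell_0\beta N+(4\ell+2)J+g\le\alpha N\,.\]
Together with~\eqref{eq-F}, this gives $|H\triangle M|\le\sqrt\alpha\,N$ for small $\alpha$.
\end{proof}

\section{Open problems}\label{sec-open}

Theorem~\ref{thm-1} determines the number of Hamilton cycles only up to a factor $e^{o(n)}$. For $t=O(n)$, the upper bound $\Xi_\eta$ counts all 2-factors, so a proportion $e^{-o(n)}$ of the 2-factors of the core are Hamilton cycles. We expect the true proportion to be polynomial in $1/n$. Our proof cannot show this, since it sets aside a linear number of edges for sprinkling.

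It is also natural to ask whether w.h.p.\ \emph{every} 2-factor of the core is within $o(n)$ edges of a Hamilton cycle. Theorem~\ref{thm-2} does not give this, because the 2-matching there must be chosen before the random edges are revealed. One way to prove it would be to find deterministic expansion conditions, valid at minimum degree 3, under which the sprinkling can be omitted.

\end{document}
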